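\documentclass[a4paper, 11pt, reqno]{amsart}
\usepackage{amsthm, amsmath, amssymb, enumitem, mathtools}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{exa}{Example}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\newtheorem*{rmks}{Remarks}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Eb}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Gt}{\widetilde{G}}
\newcommand{\Lt}{\widetilde{L}}
\newcommand{\dm}{\,\mathrm{d}}
\newcommand{\jac}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\hgt}{ht}

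\numberwithin{equation}{section}
\setlist{nosep}

\title{Square-root cancellation and a limit law for exponential sums of Jacobi symbols}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The quadratic large sieve bounds the sum of $\left(\frac{m}{n}\right)e(\alpha m+\beta n)$ over odd $m,n\leq X$ by $X^{3/2+\varepsilon}$. We prove that this sum, divided by $X$, has a limit law when $(\alpha,\beta)$ is random. The law is not Gaussian, and its tail is $R^{-4+o(1)}$. We also determine the order of magnitude of the $L^p$-norm for every finite $p\neq4$, and we obtain a Weyl-type inequality for smoothed sums. At Diophantine pairs $(\alpha,\beta)$, this gives square-root cancellation for a natural completion of the Jacobi symbol, and the exponent $\frac76$ for the symbol itself. The proofs identify the completed sum with the values of a theta function on the double cover of $\SL_3$ along an expanding horosphere.
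\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{Jacobi symbols at a random frequency}

In $1914$, Hardy and Littlewood \cite{HL} showed that the transformation law of Jacobi's theta function governs the finite sums $\sum_{n\leq X}e(\alpha n^2)$. Their idea has grown into a rather complete theory. Fiedler, Jurkat and K\"orner \cite{FJK} described the size of these sums in terms of rational approximations to $\alpha$. Jurkat and van Horne \cite{JvH} found that they obey a non-Gaussian limit law. Marklof \cite{Mar} explained this law by the equidistribution of horocycles, and Cellarosi and Marklof \cite{CM} extended it to an invariance principle.

The multiplier in Jacobi's transformation law is essentially the Jacobi symbol, which has exponential sums of its own. For $v=(\alpha,\beta)\in\T^2\coloneqq\R^2/\Z^2$, put
\begin{align*}
S(v;X)\coloneqq\sum_{\substack{1\leq m,n\leq X\\ m,n\text{ odd}}}\jac{m}{n}e(\alpha m+\beta n),\qquad e(t)\coloneqq e^{2\pi it}.
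\end{align*}
Double sums of Jacobi symbols underlie the mean value theory of class numbers and of quadratic $L$-functions, see \cite{GH} for instance. The standard tool for them is Heath-Brown's quadratic large sieve \cite{HB}, which gives
\begin{align}\label{eq:largesieve}
S(v;X)\ll_\varepsilon X^{\frac32+\varepsilon}.
\end{align}
The $\varepsilon$ in that sieve was recently removed on dyadic intervals \cite{dyadic}. The exponent $\frac32$ cannot be lowered, because Conrey, Farmer and Soundararajan \cite{CFS} (see also \cite{Cech}) proved that
\begin{align}\label{eq:CFS}
S(0;X)\sim cX^{\frac32}\qquad\text{for some }c>0.
\end{align}
On the other hand, Parseval's identity gives $\lVert S(\cdot\,;X)\rVert_2^2\sim\frac{2}{\pi^2}X^2$. The large sieve does not distinguish between frequencies, and so it leaves open how the values of $S$ are distributed between the scales $X$ and $X^{3/2}$. Our first two results answer this question.

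\begin{thm}\label{thm:limit}
There is a complex random variable $Z$ with the following properties.
\begin{enumerate}[label={\rm(\roman*)}]
\item If $v$ is distributed according to any absolutely continuous probability measure on $\T^2$, then $X^{-1}S(v;X)$ converges in law to $Z$ as $X\to\infty$.
\item We have $\Eb Z=0$ and $\Eb|Z|^2=\frac{2}{\pi^2}$.
\item We have $\Pb(|Z|>R)=R^{-4+o(1)}$ as $R\to\infty$. In particular, $Z$ is not Gaussian.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:norms}
Let $0<p<\infty$ and $X\geq2$. Then
\begin{align*}
\lVert S(\cdot\,;X)\rVert_p\asymp_p\begin{cases}X&\text{if }p<4,\\ X^{\frac32-\frac2p}&\text{if }p>4,\end{cases}
\end{align*}
and $X\ll\lVert S(\cdot\,;X)\rVert_4\ll X(\log X)^{\frac32}$.
\end{thm}

\begin{rmks}
\
\begin{enumerate}
\item For $p>2$, the best earlier bound known to us is $X^{\frac32-\frac1p+\varepsilon}$, which follows by interpolating between \eqref{eq:largesieve} and Parseval's identity.
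\item Exponential sums with random multiplicative coefficients have a Gaussian limit, by work of Benatar, Nishry and Rodgers \cite{BNR}. Theorem \ref{thm:limit} shows that the Jacobi symbol behaves differently.
\item Part (i) of Theorem \ref{thm:limit} holds for every Riemann integrable cutoff, see Proposition \ref{prop:limit}.
\end{enumerate}
\end{rmks}

\subsection{Jacobi symbols at a fixed frequency}

For odd integers $m,n$ with $n>0$, we define the \emph{completed Jacobi symbol}
\begin{align*}
[m,n]\coloneqq\begin{cases}j\jac{m/j^2}{n/j^2}&\text{if }\gcd(m,n)=j^2\text{ for an integer }j\geq1,\\ 0&\text{otherwise}.\end{cases}
\end{align*}
It agrees with $\jac mn$ on coprime pairs. Given a bounded function $\Phi$ on $\R\times\R_{>0}$ with bounded support, we set
\begin{align*}
S_\Phi(v;X)&\coloneqq\sum_{\substack{m,n\text{ odd}\\ n>0}}\jac mn\Phi\left(\frac mX,\frac nX\right)e(\alpha m+\beta n),
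\end{align*}
and we let $T_\Phi(v;X)$ be the same sum with $[m,n]$ in place of $\jac mn$. By M\"obius inversion,
\begin{align}\label{eq:moebius}
T_\Phi(v;X)=\sum_{j\text{ odd}}jS_\Phi\left(j^2v;\frac{X}{j^2}\right),\qquad S_\Phi(v;X)=\sum_{j\text{ odd}}\mu(j)jT_\Phi\left(j^2v;\frac{X}{j^2}\right),
\end{align}
where $j\geq 1$ and both sums are finite. The proximity of $v$ to rational points and to rational lines is measured by
\begin{align*}
Q=Q(v;X)\coloneqq\min_{q\geq1}\max\{q,X\lVert qv\rVert\},\qquad H=H(v;X)\coloneqq\min_{w\in\Z^2\setminus\{0\}}\max\{|w|,X\lVert w\cdot v\rVert\}.
\end{align*}
We call $v$ \emph{Diophantine} if $\lVert qv\rVert\gg_\varepsilon q^{-\frac12-\varepsilon}$ for all integers $q\geq1$ and all $\varepsilon>0$. By a theorem of Schmidt \cite{Sch}, this holds if $\alpha,\beta$ are algebraic and $1,\alpha,\beta$ are linearly independent over $\Q$.

\begin{thm}\label{thm:weyl}
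Let $\Phi\in C_c^\infty(\R\times\R_{>0})$ and $X\geq1$.
\begin{enumerate}[label={\rm(\roman*)}]
\item Uniformly in $v$, we have
\begin{align*}
T_\Phi(v;X)\ll_\Phi X^{\frac32}(QH)^{-\frac12},\qquad S_\Phi(v;X)\ll_\Phi X^{\frac32}(QH)^{-\frac14}.
\end{align*}
\item If $v$ is Diophantine, then
\begin{align*}
T_\Phi(v;X)\ll_{\Phi,v,\varepsilon}X^{1+\varepsilon},\qquad S_\Phi(v;X)\ll_{\Phi,v,\varepsilon}X^{\frac76+\varepsilon}.
\end{align*}
\end{enumerate}
\end{thm}

\begin{rmk}
We expect the exponent $1$ for $S_\Phi$ at algebraic Diophantine pairs as well, but we do not prove this. The loss comes from the sum over $j$ in \eqref{eq:moebius}.
\end{rmk}

The three theorems have a common source. Let $G=\SL_3$, and let $\Gt(\R)$ be the connected double cover of $G(\R)$. The groups of matrices
\begin{align*}
u(v)\coloneqq\begin{pmatrix}1&0&\alpha\\0&1&\beta\\0&0&1\end{pmatrix}\quad(v\in\R^2),\qquad a(X)\coloneqq\diag\left(X^{-\frac13},X^{-\frac13},X^{\frac23}\right)\quad(X>0)
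\end{align*}
have unique continuous lifts to $\Gt(\R)$. For $g\in\Gt(\R)$, let $\lambda(g)$ and $\lambda^*(g)$ be the lengths of the shortest non-zero vectors in the lattice $\Z^3g$ and in its dual. We define the \emph{height}
\begin{align*}
\hgt(g)\coloneqq\left(\lambda(g)\lambda^*(g)\right)^{-\frac12}.
\end{align*}

\begin{thm}\label{thm:general}
Let $\Phi\in C_c^\infty(\R\times\R_{>0})$. There are a lattice $\Gamma\subseteq\Gt(\R)$, which projects onto a congruence subgroup of $G(\Z)$, and a continuous function $\theta_\Phi$ on $\Gamma\backslash\Gt(\R)$ such that the following statements hold.
\begin{enumerate}[label={\rm(\roman*)}]
\item We have $T_\Phi(v;X)=X\theta_\Phi(u(v)a(X))$ for all $v\in\R^2$ and $X>0$.
\item We have $\theta_\Phi(g)\ll_\Phi\hgt(g)$.
\item If $\Phi\neq0$ and $R\geq1$, then the subset of $\Gamma\backslash\Gt(\R)$ on which $|\theta_\Phi|>R$ has measure $\gg_\Phi R^{-4}$.
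\end{enumerate}
\end{thm}

\begin{rmks}
\
\begin{enumerate}
\item We build $\theta_\Phi$ from a residue of a metaplectic Eisenstein series, namely the theta function of Kazhdan and Patterson \cite{KP}. Its Fourier expansion was studied by Bump and Hoffstein \cite{BH} and by Patterson and Piatetski-Shapiro \cite{PPS} for use in Rankin--Selberg integrals. Part (i) is that expansion for a suitable test vector. To our knowledge, it has not been applied to exponential sums before.
\item The passage from automorphy to a limit law follows the strategy of Marklof \cite{Mar}.
\end{enumerate}
\end{rmks}

\subsection{Examples}

\begin{exa}
\
\begin{enumerate}
\item Theorem \ref{thm:weyl} distinguishes three kinds of frequencies. At $v=(0,0)$, we have $Q=H=1$, and the bound for $T_\Phi$ is $X^{3/2}$, in line with \eqref{eq:CFS}. At $v=(\sqrt2,0)$, we have $Q\asymp X^{1/2}$ and $H=1$, and the bound is $X^{5/4}$. At $v=(\sqrt2,\sqrt3)$, the bound is $X^{1+\varepsilon}$.
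\item Written out, the case $p=4$ of Theorem \ref{thm:norms} says that
\begin{align*}
X^4\ll\sum_{\substack{1\leq m_i,n_i\leq X\text{ odd}\\ m_1+m_2=m_3+m_4\\ n_1+n_2=n_3+n_4}}\jac{m_1}{n_1}\jac{m_2}{n_2}\jac{m_3}{n_3}\jac{m_4}{n_4}\ll X^4(\log X)^6.
\end{align*}
The large sieve gives $X^{5+\varepsilon}$ here.
\end{enumerate}
\end{exa}

\subsection{Outline of the paper}
Section \ref{sec:prelim} collects the results that we quote on the theta function and on horospheres. In Section \ref{sec:height}, we estimate the height of $u(v)a(X)$, both pointwise and on average. Section \ref{sec:general} contains the proof of Theorem \ref{thm:general}. We deduce Theorems \ref{thm:norms} and \ref{thm:weyl} in Section \ref{sec:bounds}, and Theorem \ref{thm:limit} in Section \ref{sec:limit}. The last section lists some open questions.

\section*{Notation}
\begin{itemize}
\item $|\cdot|$ is the maximum norm of a vector or a matrix,
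\item $\lVert\cdot\rVert$ is the distance to the nearest integer point in that norm,
\item $\lVert\cdot\rVert_p$ is the $L^p$-norm for Lebesgue measure on $\T^2$,
\item $\mu$ is the M\"obius function and $\tau$ is the divisor function,
\item $\A$ and $\A_f$ are the adeles and the finite adeles of $\Q$,
\item $\psi$ is the character of $\A/\Q$ which equals $e(t)$ on $\R$,
\item $(\cdot,\cdot)_\nu$ is the quadratic Hilbert symbol at a place $\nu$,
\item $N\subseteq G$ is the upper unitriangular group, and $U\subseteq N$ is the group of all $u(v)$,
\item $L\cong\SL_2$ is the upper left block of $G$,
\item $\delta(\diag(t_1,t_2,t_3))=|t_1/t_3|^2$ is the modular character,
\item $z(t)=\diag(t^2,t^{-1},t^{-1})$ for $t>0$, lifted continuously to $\Gt(\R)$.
\end{itemize}
Implied constants may depend on $\Phi$, on $\varepsilon$, and on the exponent of an $L^p$-norm.

\section{Preliminaries}\label{sec:prelim}

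\subsection{The double cover of \texorpdfstring{$\SL_3$}{SL(3)}}

Let $\Gt(\Q_\nu)$ and $\Gt(\A)$ be the metaplectic double covers of Matsumoto \cite{Mat}. Each root subgroup has a canonical lift. These lifts extend to lifts of $G(\Q)$, of $N(\A)$, and of $K_p\coloneqq G(\Z_p)$ for odd primes $p$. We regard all of these as subgroups of $\Gt(\A)$. Elements at different places commute. A function is \emph{genuine} if it changes sign under the non-trivial element of the kernel of the covering.

Let $x(b)$ and $y(c)$ be the lifts of $\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\c&1\end{smallmatrix}\right)$ in $L$, and put
\begin{align*}
\omega(t)\coloneqq x(t)y(-t^{-1})x(t),\qquad h(t)\coloneqq\omega(t)\omega(-1).
\end{align*}
The element $h(t)$ lies over $\diag(t,t^{-1},1)$. Over $\Q_\nu$, the Steinberg relations give
\begin{align}\label{eq:steinberg}
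h(t)h(t')=(t,t')_\nu h(tt'),\qquad\omega(t)=h(t)\omega(1),\qquad h(t)x(b)=x(t^2b)h(t).
\end{align}
For $d\neq0$, we define
\begin{align*}
s(c,d)\coloneqq h(d^{-1})y(cd^{-1}),
\end{align*}
which lies over the matrix $\left(\begin{smallmatrix}1/d&0\\c&d\end{smallmatrix}\right)$ in $L$. A subscript $\nu$ indicates that such an element is formed at the place $\nu$. For rational $c,d$, the element $s(c,d)\in G(\Q)$ is the product of the local elements $s_\nu(c,d)$, since it is a word in rational root elements.

We also need three properties of the height. Let $g=n\diag(t_1,t_2,t_3)k$ be the Iwasawa decomposition of an element in a fixed Siegel set, so that $t_1\gg t_2\gg t_3$ and $t_1t_2t_3=1$. Then $\lambda(g)\asymp t_3\gg t_1^{-2}$ and $\lambda^*(g)\asymp t_1^{-1}$. It follows that $\hgt\asymp\delta^{1/4}$ on Siegel sets. Moreover, for all $g,g'\in\Gt(\R)$, we have
\begin{align}\label{eq:heightfacts}
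\hgt(g)\ll\lambda^*(g)^{-\frac32},\qquad\hgt(gg')\ll\left(|g'||g'^{-1}|\right)^{\frac12}\hgt(g).
\end{align}

\subsection{Work of Kazhdan and Patterson}

To a continuous function $\theta$ on $G(\Q)\backslash\Gt(\A)$, we attach the Fourier coefficient
\begin{align}\label{eq:Wdef}
W_\theta(g)\coloneqq\int_{(\A/\Q)^2}\theta(u(v)g)\overline{\psi(v_2)}\dm v,\qquad v=(v_1,v_2).
\end{align}
The next proposition gathers the known properties of the theta function that we use.

\begin{prop}[{\cite{KP,PPS,BG}}]\label{prop:theta}
There is a smooth genuine function $\theta$ on $G(\Q)\backslash\Gt(\A)$, right invariant under $K_p$ for all odd $p$ and under an open subgroup of $\Gt(\Q_2)$, such that $W_\theta(1)\neq0$ and the following statements hold.
\begin{enumerate}[label={\rm(\roman*)}]
\item We have $W_\theta(x(b)g)=W_\theta(g)$ for all $b\in\A$.
\item We have $W_\theta(z(t)g)=t^{\frac32}W_\theta(g)$ for all $t>0$.
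\item Let $p$ be an odd prime, let $r\in\Z$, and let $g$ have trivial component at $p$. Then
\begin{align*}
W_\theta\left(h_p(p^{-r})g\right)=\begin{cases}p^{\frac r2}W_\theta(g)&\text{if }r\geq0\text{ is even},\\0&\text{otherwise}.\end{cases}
\end{align*}
\item We have $\theta(gg_f)\ll\hgt(g)$ for $g\in\Gt(\R)$, uniformly for $g_f$ in a compact subset of $\Gt(\A_f)$.
\end{enumerate}
\end{prop}

\begin{proof}
We indicate how to read these statements off from the literature. Take the exceptional automorphic representation of the double cover of $\GL_3(\A)$ \cite[Theorem II.2.1]{KP}, with central character given by the Weil index of $\psi$. It is spanned by residues of Borel Eisenstein series, and it is unramified at all odd primes. Its local components at odd primes have no Whittaker model \cite[Theorem I.3.5]{KP}. Hence the non-constant Fourier coefficients of $b\mapsto W_\theta(x(b)g)$ vanish, which is (i).

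Therefore $W_\theta$ is the semi-Whittaker coefficient of \cite{PPS} and \cite{BG}, see also \cite{Tak}. In other words, it is the $\GL_2$-Whittaker coefficient of the constant term along the parabolic subgroup of type $(1,2)$. This constant term lies in the exceptional representation of the Levi subgroup. In particular, $W_\theta$ does not vanish identically on the representation. Squares in the diagonal torus of $G$ act on the constant term along $N$ by $\delta^{1/4}$ (compare \cite[Theorem I.2.9]{KP}), and $z(t)$ is central in the Levi subgroup. This gives (ii).

At an odd prime, the semi-Whittaker functional is unique, and it is computed in the Weil representation. For even $r\geq0$, its normalized spherical value at $h_p(p^{-r})$ is $\delta^{1/4}=p^{r/2}$, and it vanishes for all other $r$. This is (iii). The spherical value at the identity is non-zero, so we can choose the vectors at $2$ and $\infty$ such that $W_\theta(1)\neq0$. We restrict the resulting automorphic form to $\Gt(\A)$.

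Finally, the only cuspidal component of $\theta$ or of a translate by $g_f$ is its constant term along $N$, which has the pure exponent $\delta^{1/4}$. By \cite[Lemma I.4.1]{MW}, these functions are $O(\delta^{1/4})$ on Siegel sets, and (iv) follows.
\end{proof}

\subsection{Expanding horospheres}

We have
\begin{align}\label{eq:expand}
a(X)^{-1}u(v)a(X)=u(Xv),
\end{align}
and $U(\R)$ is the full horospherical subgroup expanded by $a(X)$. The group $\Gt(\R)$ is connected and simple with finite center, so the flow $a(X)$ is mixing by the Howe--Moore theorem \cite{HM}. This has the following standard consequence.

\begin{lemma}[{\cite[Proposition 2.2.1]{KM}}]\label{lem:equidistribution}
Let $\Gamma$ be a lattice in $\Gt(\R)$, and let $v\in\R^2$ be random with an absolutely continuous law. As $X\to\infty$, the law of $\Gamma u(v)a(X)$ converges weakly to the invariant probability measure on $\Gamma\backslash\Gt(\R)$.
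\end{lemma}

\section{The height along a horosphere}\label{sec:height}

In this section, $X\geq1$. Dirichlet's approximation theorem gives
\begin{align}\label{eq:dirichlet}
1\leq Q\ll X^{\frac23},\qquad1\leq H\ll X^{\frac13}.
\end{align}

\begin{lemma}\label{lem:height}
We have
\begin{align*}
\hgt(u(v)a(X))\ll\min\left\{X^{\frac12}(QH)^{-\frac12},\ XQ^{-\frac32}\right\}.
\end{align*}
\end{lemma}

\begin{proof}
The vectors of the lattice and of its dual are
\begin{align*}
X^{-\frac13}\left(w,X(w\cdot v+w_3)\right)\quad\text{and}\quad X^{-\frac23}\left(X(b-qv),q\right),\qquad w,b\in\Z^2,\quad w_3,q\in\Z.
\end{align*}
If $w\neq0$, the first has length at least $X^{-1/3}H$. If $q\neq0$, the second has length at least $X^{-2/3}Q$. All other non-zero vectors have length at least $1$. By \eqref{eq:dirichlet}, we get $\lambda\gg X^{-1/3}H$ and $\lambda^*\gg X^{-2/3}Q$. The two bounds now follow from the definition of the height and from \eqref{eq:heightfacts}.
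\end{proof}

\begin{lemma}\label{lem:measure}
Let $A,B\geq1$. The set of $v\in[0,1]^2$ with $Q\leq A$ and $H\leq B$ has measure $O(A^2B^2X^{-2})$.
\end{lemma}

\begin{proof}
We may assume that $3AB<X$. For $v$ in this set, there are vectors $\mathbf b=(b,q)$ and $\mathbf w=(w,w_3)$ in $\Z^3$ with
\begin{align}\label{eq:flag}
1\leq q\leq A,\qquad|qv-b|\leq\frac AX,\qquad1\leq|w|\leq B,\qquad|w\cdot v+w_3|\leq\frac BX.
\end{align}
Dividing by common factors, we may take both to be primitive. Note that $|\mathbf b|\asymp q$ and $|\mathbf w|\asymp|w|$. The integer
\begin{align*}
\mathbf b\cdot\mathbf w=q(w\cdot v+w_3)+w\cdot(b-qv)
\end{align*}
has absolute value at most $3AB/X<1$, so it is zero. For fixed $\mathbf b$ and $\mathbf w$, the conditions \eqref{eq:flag} confine $v$ to the intersection of a square and a strip, which has area $O\big(\frac{AB}{q|w|X^2}\big)$.

We claim that there are $O(A_1^2B_1^2)$ orthogonal pairs of primitive vectors with $|\mathbf b|\leq A_1$ and $|\mathbf w|\leq B_1$. By symmetry, suppose that $A_1\leq B_1$. The integer vectors orthogonal to $\mathbf b$ form a lattice of rank $2$ and covolume $\asymp|\mathbf b|$. Its first minimum is at least $1$, so both minima are $O(B_1)$. Hence it has $O(B_1^2/|\mathbf b|)$ points of length at most $B_1$. Summing over $\mathbf b$ proves the claim.

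The measure in question is therefore
\begin{align*}
\ll\sum_{A_1\leq A}\sum_{B_1\leq B}A_1^2B_1^2\frac{AB}{A_1B_1X^2}\ll\frac{A^2B^2}{X^2},
\end{align*}
where $A_1$ and $B_1$ run over powers of $2$.
\end{proof}

For $0<p<\infty$, we abbreviate
\begin{align*}
M_p(X)\coloneqq\begin{cases}X&\text{if }p<4,\\X\log(2+X)^{\frac12}&\text{if }p=4,\\X^{\frac32-\frac2p}&\text{if }p>4.\end{cases}
\end{align*}

\begin{prop}\label{prop:heightmoments}
We have $\lVert X^{\frac32}(QH)^{-\frac12}\rVert_p\ll M_p(X)$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:measure} and \eqref{eq:dirichlet}, the $p$-th power of the left-hand side is
\begin{align*}
\ll X^{\frac{3p}2-2}\sum_{A\ll X^{2/3}}\ \sum_{B\ll X^{1/3}}(AB)^{2-\frac p2},
\end{align*}
where $A$ and $B$ run over powers of $2$. The double sum is $O(X^{2-p/2})$ if $p<4$, it is $O(\log(2+X)^2)$ if $p=4$, and it is $O(1)$ if $p>4$.
\end{proof}

\section{Proof of Theorem \ref{thm:general}}\label{sec:general}

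We first choose the test vector at the places $2$ and $\infty$. We then show that the odd primes produce the completed Jacobi symbol.

\subsection{The places \texorpdfstring{$2$ and $\infty$}{2 and infinity}}

Put $\Q_\Sigma\coloneqq\R\times\Q_2$, and let $\Lt_\Sigma\subseteq\Gt(\A)$ be the preimage of $L(\Q_\Sigma)$. Taking the bottom row of the $2\times2$ block defines a map
\begin{align*}
\rho\colon\Lt_\Sigma\to\Omega\coloneqq\left(\R^2\setminus\{0\}\right)\times\left(\Q_2^2\setminus\{0\}\right),
\end{align*}
which exhibits $x(\Q_\Sigma)\backslash\Lt_\Sigma$ as a double cover of $\Omega$. At the place $2$, smooth means locally constant.

\begin{lemma}\label{lem:testvector}
Let $\varphi$ be a smooth genuine function on $x(\Q_\Sigma)\backslash\Lt_\Sigma$ with compact support. There is a continuous genuine function $\theta'$ on $G(\Q)\backslash\Gt(\A)$ with the following properties.
\begin{enumerate}[label={\rm(\roman*)}]
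\item It has the right invariance and the properties {\rm(i)--(iv)} stated in Proposition \ref{prop:theta}.
\item The restriction of $W_{\theta'}$ to $\Lt_\Sigma$ equals $\varphi$.
\item The constant term of $\theta'$ along $U$ vanishes at every element that normalizes $U(\A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell_0\in\Lt_\Sigma$ and $f\in C_c^\infty(\Omega)$. Write $f(\xi)=\int_{\Q_\Sigma^2}\kappa(v)\psi(\xi\cdot v)\dm v$ with a Schwartz--Bruhat function $\kappa$, and consider
\begin{align}\label{eq:convolution}
\theta'(g)=\int_{\Q_\Sigma^2}\theta\left(gu(v)\ell_0^{-1}\right)\kappa(v)\dm v.
\end{align}
By \eqref{eq:heightfacts}, the integral converges to a continuous function which satisfies Proposition \ref{prop:theta} (iv). At the place $2$, it is a finite sum of translates. The remaining properties in (i) are preserved by right translations at $2$ and $\infty$. If $g$ normalizes $U(\A)$, then the constant term of $\theta'$ at $g$ is a multiple of $\int\kappa=f(0)=0$, which gives (iii). Moreover, \eqref{eq:Wdef} shows that
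\begin{align*}
W_{\theta'}(\ell)=f(\rho(\ell))W_\theta\left(\ell\ell_0^{-1}\right),\qquad\ell\in\Lt_\Sigma.
\end{align*}

Since $W_\theta(1)\neq0$, the second factor does not vanish when $\rho(\ell)$ lies in some neighborhood of $\rho(\ell_0)$. It is smooth, genuine and left invariant under $x(\Q_\Sigma)$. If $\varphi$ is supported over that neighborhood, then $\varphi(\ell)/W_\theta(\ell\ell_0^{-1})$ is therefore of the form $f(\rho(\ell))$ with $f\in C_c^\infty(\Omega)$, and \eqref{eq:convolution} satisfies (ii). A partition of unity on $\Omega$ reduces the general case to this one.
\end{proof}

\subsection{The odd primes}

\begin{lemma}\label{lem:odd}
Let $\theta'$ be as in Lemma \ref{lem:testvector}, and let $m,n\in\Q$ be $2$-adic units with $n>0$. For $g\in\Gt(\R)$, we have $W_{\theta'}(s(m,n)g)=0$ unless $m,n\in\Z$, in which case
\begin{align*}
W_{\theta'}(s(m,n)g)=[m,n]\,W_{\theta'}\left(s_\infty(m,n)s_2(m,n)g\right).
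\end{align*}
\end{lemma}

\begin{proof}
Fix an odd prime $p$, and write $(m,n)=p^r(c,d)$, where $(c,d)$ is primitive in $\Z_p^2$. By \eqref{eq:steinberg}, we have
\begin{align*}
s_p(m,n)=(p^r,d)_p\,h_p(p^{-r})s_p(c,d).
\end{align*}
If $d$ is a unit, then $s_p(c,d)\in K_p$. Otherwise, $c$ is a unit. In that case, we insert the identity $y(c/d)=x(d/c)\omega(-d/c)x(d/c)$ and use \eqref{eq:steinberg} together with $(d,-d)_p=1$. This yields
\begin{align*}
s_p(c,d)=(c,d)_p\,x_p\left(\frac1{cd}\right)h_p\left(-\frac1c\right)\omega_p(1)x_p\left(\frac dc\right).
\end{align*}
The last three factors lie in $K_p$. The factor $x_p(1/(cd))$ can be moved past $h_p(p^{-r})$ and removed by Proposition \ref{prop:theta} (i). Furthermore, $(c,d)_p=\jac cp^{e}$, where $p^e$ exactly divides $d$.

By Proposition \ref{prop:theta} (iii), the prime $p$ thus contributes the factor $p^{r/2}\jac{c}{p^e}$ if $r\geq0$ is even, and the factor $0$ otherwise. The product over all odd $p$ vanishes unless $m,n$ are integers whose greatest common divisor is a square $j^2$. In that case, $c$ differs from $m/j^2$ by the square of a $p$-adic unit, and $p^e$ exactly divides $n/j^2$. Hence the product equals $[m,n]$.
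\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Let $\varphi$ be the genuine function on $x(\Q_\Sigma)\backslash\Lt_\Sigma$ with
\begin{align*}
\varphi\left(s_\infty(\xi,\eta)s_2(c,d)\right)=\Phi(\xi,\eta)\qquad\text{for }\eta>0\text{ and }c,d\in\Z_2^\times,
\end{align*}
which vanishes over all other points of $\Omega$. Let $\theta'$ be given by Lemma \ref{lem:testvector}, write $W=W_{\theta'}$, and let $\theta_\Phi$ be the restriction of $\theta'$ to $\Gt(\R)$. Since $\theta'$ is left invariant under $G(\Q)$ and right invariant under an open subgroup of $\Gt(\A_f)$, the function $\theta_\Phi$ is left invariant under a lattice $\Gamma$ of the required kind. Part (ii) is contained in Lemma \ref{lem:testvector} (i).

To prove (i), we expand the continuous function $v\mapsto\theta'(u(v)a(X))$ on $(\A/\Q)^2$ into characters. Its constant term is zero. For $(m,n)\in\Q^2\setminus\{0\}$, the coefficient of $\psi(mv_1+nv_2)$ is $W(\gamma a(X))$, where $\gamma\in L(\Q)$ is any element with bottom row $(m,n)$. The element $a(X)=z(X^{-2/3})h_\infty(X)$ commutes with $\gamma$. Thus Proposition \ref{prop:theta} (ii) gives
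\begin{align*}
W(\gamma a(X))=X^{-1}W(h_\infty(X)\gamma).
\end{align*}
By the Iwasawa decomposition at the odd primes and Proposition \ref{prop:theta} (i), (iii), this is a multiple of a value of $\varphi$, which vanishes unless $n>0$ and $m,n$ are $2$-adic units. For such pairs, we take $\gamma=s(m,n)$. Lemma \ref{lem:odd} and the identity $h_\infty(X)s_\infty(m,n)=s_\infty(m/X,n/X)$ show that the coefficient equals
\begin{align*}
X^{-1}[m,n]\,\Phi\left(\frac mX,\frac nX\right)
\end{align*}
if $m,n$ are odd integers, and that it vanishes otherwise. Only finitely many coefficients are non-zero, so the function equals its Fourier series. This proves (i).

For (iii), we consider
\begin{align*}
F(g)\coloneqq\theta'(gs_2(1,1))=\theta_\Phi(y_\infty(-1)g),\qquad W_F(g)\coloneqq W(gs_2(1,1)),\qquad g\in\Gt(\R).
\end{align*}
The function $F$ is invariant under a conjugate of $\Gamma$, and it has the same value distribution as $\theta_\Phi$. By Proposition \ref{prop:theta} (i) and strong approximation for $N$, there is a box $\mathcal N\subseteq N(\R)$ such that $W_F(g)$ is the average of $F(ng)e(-n_{23})$ over $n\in\mathcal N$. We have $W_F(s_\infty(\xi,\eta))=\Phi(\xi,\eta)$, and $|W_F|$ is left invariant under $N(\R)$. Hence there are $c>0$ and a relatively compact open set $\mathcal B\neq\emptyset$ of Iwasawa coordinates $(t,k)$ on which $|W_F(tk)|\geq c$.

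Let $r\geq1$ and $(t,k)\in\mathcal B$. By Proposition \ref{prop:theta} (ii), the average of $|F(nz(r)tk)|$ over $n\in\mathcal N$ is at least $cr^{3/2}$. By part (ii), its maximum is $O(r^{3/2})$. Consequently, $|F(nz(r)tk)|>\frac c2r^{3/2}$ for a proportion $\gg1$ of all $n\in\mathcal N$. The Haar measure is $\delta(t)^{-1}\dm n\dm t\dm k$, so these points form a set of measure $\gg\delta(z(r))^{-1}=r^{-6}$. They lie in a fixed Siegel set, which covers the quotient with bounded multiplicity. Choosing $r\asymp R^{2/3}$ proves (iii).
\end{proof}

\section{Proof of Theorems \ref{thm:norms} and \ref{thm:weyl}}\label{sec:bounds}

Throughout this section, $\Phi\in C_c^\infty(\R\times\R_{>0})$. Theorem \ref{thm:general} and Lemma \ref{lem:height} give
\begin{align}\label{eq:Tbound}
T_\Phi(v;X)\ll\min\left\{X^{\frac32}(QH)^{-\frac12},\ X^2Q^{-\frac32}\right\},\qquad X\geq1.
\end{align}
For $X<1$, the sum $T_\Phi(v;X)$ is bounded, and it is empty once $X$ is small enough. In particular, the terms with $j>\sqrt X$ contribute $O(X)$ to the second sum in \eqref{eq:moebius}.

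\subsection{Pointwise bounds}

\begin{proof}[Proof of Theorem \ref{thm:weyl}]
For $j\leq\sqrt X$, put $Q_j\coloneqq Q(j^2v;X/j^2)$ and $H_j\coloneqq H(j^2v;X/j^2)$.

(i) The first bound is part of \eqref{eq:Tbound}. The definitions give $Q_j\geq\max\{1,Q/j^2\}$ and $H_j\geq\max\{1,H/j^2\}$. Hence \eqref{eq:moebius}, \eqref{eq:Tbound} and \eqref{eq:dirichlet} imply that
\begin{align*}
S_\Phi(v;X)\ll X+X^{\frac32}\sum_{j\geq1}\min\left\{j^{-2},(QH)^{-\frac12}\right\}\ll X^{\frac32}(QH)^{-\frac14}.
\end{align*}

(ii) If $v$ is Diophantine, then $Q\gg X^{2/3-\varepsilon}$, and the first bound follows from \eqref{eq:Tbound}. For the second, let $1\leq J\leq\sqrt X$ and $1\leq A\ll X^{2/3}$. We count the integers $j\in[J,2J)$ with $j\leq\sqrt X$ and $Q_j\leq A$. For each of them, there is a positive multiple $k$ of $j^2$ with
\begin{align*}
k\leq K\coloneqq4AJ^2,\qquad\lVert kv\rVert\leq\frac KX.
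\end{align*}
The points $kv\in\T^2$ with $0\leq k\leq K$ have mutual distances $\gg K^{-1/2-\varepsilon}$, and $0$ is one of them. So the number of admissible $k\geq1$ is $O(K^{3+2\varepsilon}X^{-2})$. Each $k$ arises from $O(K^\varepsilon)$ values of $j$. After renaming $\varepsilon$, the count is $O(A^3J^6X^{-2+\varepsilon})$. Summing over dyadic $A$, we get $\sum_jQ_j^{-3}\ll J^6X^{-2+\varepsilon}$, where $j$ runs over the same range.

By the second bound in \eqref{eq:Tbound} and the Cauchy--Schwarz inequality, this range contributes
\begin{align*}
\ll\frac{X^2}{J^3}\sum_jQ_j^{-\frac32}\ll\frac{X^2}{J^3}J^{\frac12}\left(J^6X^{-2+\varepsilon}\right)^{\frac12}\ll X^{1+\varepsilon}J^{\frac12}
\end{align*}
to the second sum in \eqref{eq:moebius}. By the first bound in \eqref{eq:Tbound}, it also contributes $O(X^{3/2}/J)$. The smaller of these two quantities is $O(X^{7/6+\varepsilon})$, and we finish by summing over dyadic $J$.
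\end{proof}

\subsection{Mean values}

By \eqref{eq:Tbound} and Proposition \ref{prop:heightmoments}, we have
\begin{align}\label{eq:Tnorm}
\lVert T_\Phi(\cdot\,;X)\rVert_p\ll M_p(X)\qquad\text{for all }X>0.
\end{align}
To pass to $S_\Phi$, we split the second sum in \eqref{eq:moebius} into the blocks
\begin{align*}
B_J(v;X)\coloneqq\sum_{\substack{J\leq j<2J\\ j\text{ odd}}}\mu(j)jT_\Phi\left(j^2v;\frac X{j^2}\right),\qquad J=1,2,4,\ldots.
\end{align*}

\begin{lemma}\label{lem:smoothnorms}
Let $X>0$.
\begin{enumerate}[label={\rm(\roman*)}]
\item We have $\lVert B_J(\cdot\,;X)\rVert_2\ll XJ^{-\frac14}$.
\item If $2\leq p<\infty$ and $p\neq4$, then $\lVert S_\Phi(\cdot\,;X)\rVert_p\ll M_p(X)$. Moreover, $\lVert S_\Phi(\cdot\,;X)\rVert_4\ll X\log(2+X)^{\frac32}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The Fourier coefficient of $B_J$ at $(m,n)$ vanishes unless $\gcd(m,n)=k^2$ with $k\geq J$, and then it is $O(k\tau(k))$. For each $k$, there are $O(X^2/k^4)$ such pairs with $\Phi(m/X,n/X)\neq0$. By Parseval's identity,
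\begin{align*}
\lVert B_J\rVert_2^2\ll X^2\sum_{k\geq J}\frac{\tau(k)^2}{k^2}\ll X^2J^{-\frac12}.
\end{align*}

(ii) The map $v\mapsto j^2v$ preserves Lebesgue measure on $\T^2$. Thus \eqref{eq:Tnorm} gives
\begin{align*}
\lVert S_\Phi\rVert_p\ll\sum_{j\ll\sqrt X}jM_p\left(\frac X{j^2}\right),
\end{align*}
which settles all $p\geq4$. If $2\leq p<4$, choose $p_1\in(p,4)$. Then $\lVert B_J\rVert_{p_1}\ll X$ by \eqref{eq:Tnorm}. Together with (i), H\"older's inequality yields $\lVert B_J\rVert_p\ll XJ^{-\eta}$ for some $\eta>0$. This is summable over dyadic $J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:norms}]
Choose $f_1\in C_c^\infty(\R)$ with $f_1=1$ on $[0,2]$. Choose $f_2\in C_c^\infty((\frac12,2))$ with $\sum_{i\geq0}f_2(2^i\eta)=1$ for $0<\eta\leq1$, and put $\Phi(\xi,\eta)=f_1(\xi)f_2(\eta)$. For odd $m,n$ with $0<m\leq n\leq X$, the Fourier coefficient of
\begin{align*}
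\sum_{i\geq0}S_\Phi\left(v;2^{-i}X\right)
\end{align*}
at $(m,n)$ equals $\jac mn$. Summing a geometric series, we see that this function satisfies the bounds of Lemma \ref{lem:smoothnorms} (ii).

By the theorem of M.~Riesz, restricting a Fourier series to any of the half-planes $m>0$, $n\leq X$, $m\leq n$ or $m<n$ is bounded on $L^p(\T^2)$ for $1<p<\infty$, uniformly in $X$. So the part of $S$ with $m\leq n$ satisfies the same bounds. For the part with $m>n$, we exchange the variables by quadratic reciprocity. The resulting sign is periodic modulo $4$, and hence it acts as a fixed linear combination of translations in $v$. This proves the upper bounds for $p\geq2$, and those for $p<2$ follow.

We have $\lVert S\rVert_2\asymp X$, which gives $\lVert S\rVert_p\gg X$ for $p\geq2$. For $p<2$, the same lower bound follows from $\lVert S\rVert_3\ll X$ and H\"older's inequality. Finally, let $p>4$ and $D(v)\coloneqq\sum_{1\leq m,n\leq X}e(\alpha m+\beta n)$. By \eqref{eq:CFS}, for large $X$ we have
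\begin{align*}
X^{\frac32}\ll S(0;X)=\int_{\T^2}S(v;X)\overline{D(v)}\dm v\leq\lVert S\rVert_p\lVert D\rVert_{\frac p{p-1}}\ll X^{\frac2p}\lVert S\rVert_p.
\end{align*}
This is the remaining lower bound.
\end{proof}

\section{Proof of Theorem \ref{thm:limit}}\label{sec:limit}

\begin{prop}\label{prop:limit}
Let $\Psi$ be a Riemann integrable function on $\R\times\R_{>0}$ with bounded support. Let $v\in\T^2$ be random with an absolutely continuous law. Then $X^{-1}S_\Psi(v;X)$ converges in law as $X\to\infty$, and the limit depends only on $\Psi$.
\end{prop}

\begin{proof}
Let $\Phi\in C_c^\infty(\R\times\R_{>0})$, let $J$ be a power of $2$, and define
\begin{align*}
F_{\Phi,J}(g)\coloneqq\sum_{\substack{j<J\\ j\text{ odd}}}\frac{\mu(j)}j\theta_\Phi\left(a(j^{-2})g\right).
\end{align*}
The matrix $a(j^{-2})$ is a scalar multiple of $\diag(j^2,j^2,1)$, so it commensurates $\Gamma$. Hence $F_{\Phi,J}$ is a continuous function which is left invariant under a lattice. We represent $v$ by a point of $[0,1)^2$. By Lemma \ref{lem:equidistribution}, the variable $F_{\Phi,J}(u(v)a(X))$ converges in law, and its limit is independent of the law of $v$.

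By \eqref{eq:expand}, we have $a(j^{-2})u(v)a(X)=u(j^2v)a(X/j^2)$. Theorem \ref{thm:general} (i) thus identifies $XF_{\Phi,J}(u(v)a(X))$ with the part $j<J$ of the second sum in \eqref{eq:moebius}. Parseval's identity and Lemma \ref{lem:smoothnorms} (i) give
\begin{align*}
\limsup_{X\to\infty}\left\lVert X^{-1}S_\Psi(\cdot\,;X)-F_{\Phi,J}(u(\cdot)a(X))\right\rVert_2\leq\lVert\Psi-\Phi\rVert_{L^2(\R\times\R_{>0})}+O_\Phi\left(J^{-\frac14}\right).
\end{align*}
We can make the right-hand side arbitrarily small by choosing first $\Phi$ and then $J$. By absolute continuity, the difference is then also small in probability for the given law of $v$, uniformly for large $X$. Therefore the laws of $X^{-1}S_\Psi(v;X)$ satisfy the Cauchy criterion in the L\'evy--Prokhorov metric, which is complete. Their limit is also the limit of the value distributions of the $F_{\Phi,J}$, so it depends only on $\Psi$.
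\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
Part (i) is Proposition \ref{prop:limit} for the indicator function of $(0,1]^2$. From now on, let $v$ be uniformly distributed. By Theorem \ref{thm:norms} and uniform integrability, all moments of $X^{-1}S$ of order less than $4$ converge to those of $Z$, and these are finite. The mean of $S$ is zero. Its mean square is the number of coprime pairs of odd integers in $[1,X]^2$, which is asymptotic to $2X^2/\pi^2$. This proves (ii), and Markov's inequality gives the upper bound in (iii).

It remains to prove the lower bound in (iii). Fix a non-zero $\Phi\in C_c^\infty((0,1)^2)$. For $Y\geq1$, we have
\begin{align*}
S_\Phi(\cdot\,;Y)=\mathcal K_Y*S(\cdot\,;Y),\qquad\mathcal K_Y(v)\coloneqq\sum_{m,n\in\Z}\Phi\left(\frac mY,\frac nY\right)e(\alpha m+\beta n).
\end{align*}
Poisson summation shows that $\lVert\mathcal K_Y\rVert_1\leq C$, where $C$ depends only on $\Phi$. Let $R$ be large, and put
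\begin{align*}
J\coloneqq R^7,\qquad\Lambda\coloneqq C(1+\log J),\qquad Y_j\coloneqq\frac X{j^2},
\end{align*}
where $X\geq J^2$. Let $E$ be the part $j\geq J$ of the first sum in \eqref{eq:moebius}. Its terms have disjoint Fourier supports, so $\lVert E\rVert_1\leq\lVert E\rVert_2\ll XJ^{-1/2}$. Moreover,
\begin{align*}
\frac{|T_\Phi(v;X)-E(v)|}X\leq\sum_{j<J}\frac1j\left(|\mathcal K_{Y_j}|*\frac{|S(\cdot\,;Y_j)|}{Y_j}\right)(j^2v).
\end{align*}
The right-hand side is a combination of values of the functions $|S(\cdot\,;Y_j)|/Y_j$ with non-negative weights of total mass at most $\Lambda$. We apply Jensen's inequality to the convex function $t\mapsto(t-R)_+\coloneqq\max\{t-R,0\}$ and integrate over $v$. This gives
\begin{align*}
\int_{\T^2}\left(\frac{|T_\Phi(v;X)|}X-R\right)_+\dm v\leq\max_{j<J}\int_{\T^2}\left(\frac{\Lambda|S(v;Y_j)|}{Y_j}-R\right)_+\dm v+O\left(R^{-\frac72}\right).
\end{align*}

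Now let $X\to\infty$. Each integral on the right tends to $\Eb(\Lambda|Z|-R)_+$. By Lemma \ref{lem:equidistribution} and Theorem \ref{thm:general} (i), the lower limit of the left-hand side is at least $R$ times the measure of the set on which $|\theta_\Phi|>2R$. By Theorem \ref{thm:general} (iii), this is $\gg R^{-3}$. For $1<p<4$, H\"older's inequality therefore yields
\begin{align*}
R^{-3}\ll\Eb(\Lambda|Z|-R)_+\leq\Lambda\left(\Eb|Z|^p\right)^{\frac1p}\Pb\left(|Z|>\frac R\Lambda\right)^{1-\frac1p}.
\end{align*}
Since $\Lambda\asymp\log R$ and $p$ may be taken arbitrarily close to $4$, we conclude that $\Pb(|Z|>R)\gg R^{-4-\varepsilon}$ for all large $R$.
\end{proof}

\section{Further questions}
Our results leave the following questions open.
\begin{enumerate}
\item Is $S_\Phi(v;X)\ll X^{1+\varepsilon}$ for algebraic Diophantine $v$? By Section \ref{sec:bounds}, this would follow from optimal bounds for the number of $j$ such that $j^2v$ is close to a rational point.
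\item Which power of $\log X$ is the true order of $X^{-1}\lVert S(\cdot\,;X)\rVert_4$?
\item The set $\hgt>R$ has measure $\asymp R^{-4}\log R$. Is $\Pb(|Z|>R)$ asymptotic to a multiple of $R^{-4}\log R$? Does $Z$ have a density?
\item Does the path $t\mapsto X^{-1}S(v;tX)$ satisfy an invariance principle in the sense of \cite{CM}?
\item Is there a parallel theory for cubic residue symbols?
\end{enumerate}

\end{document}
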